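\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{construction}[subsection]{Construction}

\newcommand{\HH}{\mathrm{HH}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
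\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Fun}{Fun}

\title[Log Hochschild homology and Artin characters]{Logarithmic Hochschild homology and \\ Serre's conjecture on Artin characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Serre's conjecture on Artin characters: when a finite group acts on a regular local ring with an isolated fixed point and trivial residue extension, the fixed point multiplicities assemble to a character of the group, and this character is realizable over $\Q_\ell$. To our knowledge, the conjecture was open in mixed characteristic in all dimensions greater than two. We interpret the multiplicities as growth rates of twisted Hochschild homology. Logarithmic Hochschild homology computes these growth rates for semistable schemes, and a trace on $K$-theoretic correspondences carries the result along alterations. Resolution of singularities is not used.
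\end{abstract}

\maketitle

\section{Introduction}

Hochschild homology sorts ring extensions by how badly they ramify. It satisfies base-change along \'etale maps \cite{WG91}, and so does its topological refinement \cite{Mat17}. Tame ramification destroys this property, but a logarithmic structure restores it: Lundemo \cite[Theorem 8.1]{Lun21} shows that Rognes' logarithmic $\THH$ \cite{Rog09, RSS15} satisfies base-change along tamely ramified extensions of complete discrete valuation rings. What the logarithmic theory retains of a ramified extension is therefore its wild part, and one would like to know what structure this part has.

For a Galois extension of local fields, the classical answer is that the ramification numbers form a character of the Galois group. This is Artin's theorem, which rests on the Hasse--Arf theorem. In 1960 Serre conjectured that the same holds in every dimension. In this paper we use logarithmic Hochschild homology to prove his conjecture.

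\subsection{Artin characters in higher dimensions}\label{ss:setup}
Let $A$ be a regular local ring with maximal ideal $\fm$, and let $G$ be a finite group of automorphisms of $A$. For $\sigma\in G$, let $I_\sigma$ be the ideal generated by the elements $\sigma(a)-a$ with $a \in A$. Following Serre \cite[Section 6]{Ser60}, assume that
\begin{enumerate}
\item the ring $A^G$ is noetherian and $A$ is a finite $A^G$-module;
\item the number $i(\sigma)=\length(A/I_\sigma)$ is finite for every $\sigma\neq 1$;
\item the map $A^G\to A/\fm$ is surjective.
\end{enumerate}
Define a class function on $G$ by
\[a_G(\sigma)=-i(\sigma)\quad\text{for }\sigma\neq1,\qquad a_G(1)=\sum_{\sigma\neq1}i(\sigma).\]

\begin{theorem}[Serre's conjecture]\label{thm:main}
The function $a_G$ is the character of a representation of $G$. For every prime $\ell$ that is invertible in $A$, this representation is realizable over $\Q_\ell$.
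\end{theorem}

Thus every character $\psi$ of $G$ has an Artin conductor $\langle a_G,\psi\rangle$ which is a non-negative integer. This is a Hasse--Arf theorem in arbitrary dimension. As in dimension one, the wild part of $a_G$ has an integral refinement. We write $\reg_G$ for the character of the regular representation.

\begin{corollary}\label{cor:swan}
For every prime $\ell$ that is invertible in $A$, the Swan character $\sw_G=a_G-(\reg_G-1)$ is the character of a projective $\Z_\ell[G]$-module.
\end{corollary}

In dimension one, Theorem \ref{thm:main} is due to Artin and, for the rationality, to Serre \cite{Ser60}. We use this case as an input. In dimension two it was proved by Kato--Saito--Saito \cite{KSS88} in equal characteristic and by Kato--Saito \cite{KS13} in mixed characteristic; see also the earlier work of Abbes \cite{Abb00}. Abe \cite{Abe24} proved it in equal characteristic in all dimensions. Our argument treats all characteristics and dimensions at once.

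\subsection{Lefschetz numbers as growth rates}
In equal characteristic, $i(\sigma)$ is the intersection number of the graph of $\sigma$ with the diagonal. In mixed characteristic there is no base field over which to form this intersection, and Hochschild homology provides a substitute. If $A/\fm$ is algebraically closed of characteristic $p$ and $A$ is complete, then the $\sigma$-twisted groups $\pi_q\THH(A;\sigma)$ have length $i(\sigma)$ for even $q \geq 0$ and vanish for odd $q$. The same is true of Hochschild homology over the Witt vectors (Proposition \ref{prop:bokstedt}), which is the version we work with.

We therefore define the \emph{Lefschetz number} $\Lambda(Y,h)$ of an automorphism $h$ of a regular scheme $Y$ as the rate at which the Euler characteristic of its twisted Hochschild homology grows. We show that these numbers are characters by induction on the dimension.

\subsection{The semistable formula}
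For a discrete valuation ring, the growth rate of twisted \emph{logarithmic} Hochschild homology is minus the Swan character. The log Hochschild homology of a semistable family is a perfect module over that of its base, and this leads to the inductive step:

\begin{theorem}[Proposition \ref{prop:semistable}]\label{thm:introsemi}
Let a finite group $H$ act strictly on a strictly semistable scheme $Y$ over a trait, and let $\sw$ be the Swan character of its action on the trait. Let $D^{(j)}$ be the disjoint union of the $j$-fold intersections of components of the special fiber. If the fixed locus of $h\in H$ is a proper subscheme of the special fiber, then
\[\Lambda(Y,h)=\sum_{j\geq1}(-1)^{j-1}\bigl(1-j\cdot\sw(h)\bigr)\,\Lambda(D^{(j)},h).\]
\end{theorem}

Here and below, ``proper'' means proper over the residue field, and the containment is set-theoretic. The formula is local around the fixed locus. Its right-hand side involves only schemes of smaller dimension and a character supplied by the one-dimensional theory.

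\subsection{Lefschetz numbers of singular schemes}
Semistable models are only known to exist after an alteration, and alterations bring in singular subschemes. We handle these by observing that $\Lambda$ is a trace on the category of $K$-theoretic correspondences between regular schemes projective over $\Spec A$. Every projective $A$-scheme, however singular, defines a perfect module over this category. It thereby acquires Lefschetz numbers, and these satisfy descent along Galois alterations (Proposition \ref{prop:lefschetz}). The induction is carried out in this generality in Theorem \ref{thm:general}.

\subsection{Relation to other work}
The growth rate is a variant of the localized intersection product of Kato--Saito \cite{KS04}, which is defined by stable $\mathrm{Tor}$-groups. The use of log diagonals and semistable alterations to produce Swan characters is theirs, and Theorem \ref{thm:introsemi} is a local relative of the formulas they prove on the way to Bloch's conductor formula. The idea of treating such intersection numbers as categorical traces appears in work of To\"en--Vezzosi \cite{TV22} and Beraldo--Pippi \cite{BP24}. The passage from regular to singular schemes adapts the weight complexes of Gillet--Soul\'e \cite{GS09}. Our contribution is to run this passage over $\Spec A$ with a twist by $\sigma$, which isolates the contribution of a single fixed point without any compactification, and to iterate the semistable formula along a system of parameters of $A^G$.

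\subsection{Outline}
Section \ref{sec:twisted} introduces growth rates and twisted Hochschild homology. Section \ref{sec:log} treats the logarithmic version and proves the semistable formula. In Section \ref{sec:singular} we extend Lefschetz numbers to singular schemes, and in Section \ref{sec:proof} we prove Theorem \ref{thm:main} and Corollary \ref{cor:swan}.

\section{Twisted Hochschild homology}\label{sec:twisted}

\subsection{Conventions}
We fix an algebraically closed field $k$ of characteristic $p>0$, its ring of Witt vectors $W$, and a prime $\ell\neq p$. Schemes, stacks and their automorphisms are over $W$; this includes $k$-schemes. In Sections \ref{sec:twisted}--\ref{sec:singular}, tensor products and fiber products are derived unless we say otherwise. We write $\pi_q$ for the homology of a complex. If a complex is bounded with homology of finite length, then $\chi$ denotes the alternating sum of the lengths. The local rings over which we measure lengths have residue field $k$, so lengths may always be computed over $W$.

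\begin{definition}
A complex $C$ of $W$-modules is \emph{moderate} if it is bounded below and the lengths of the $\pi_qC$ are finite and bounded independently of $q$. Its \emph{growth rate} is the real number
\[\rho(C)=\lim_N\ \frac1N\sum_{q<2N}(-1)^q\length(\pi_qC),\]
where the limit is taken along a fixed non-principal ultrafilter on $\mathbb N$.
\end{definition}

Moderate complexes are closed under shifts, cofibers and retracts. In a cofiber sequence of such complexes the partial sums above are additive up to a bounded error, so $\rho$ is additive.

\begin{lemma}\label{lem:perfect}
Let $R$ be a connective derived commutative $W$-algebra such that $\pi_0R$ is local with residue field $k$, and let $C$ be a perfect $R$-module.
\begin{enumerate}
\item If $R$ is moderate, then so is $C$, and $\rho(C)=\rho(R)\,\chi(C\otimes_Rk)$.
\item Suppose that $\cO=\pi_0R$ is a discrete valuation ring, that the $\cO$-modules $\pi_qR$ have a bounded number of generators, and that their rank is constant for large $q$. If $\bar C=C\otimes_R\cO$ is torsion, then $C$ is moderate and $\rho(C)=0=\chi(C\otimes_Rk)$.
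\end{enumerate}
\end{lemma}

\begin{proof}
Since $\pi_0R$ is local, $C$ is built from finitely many shifts of $R$. This gives (1).

For (2), let $M$ be an $\cO$-module with at most $m$ generators. The homology of $\bar C\otimes_\cO M$ lies in a range of degrees independent of $M$, its total length is bounded in terms of $m$, and $\chi(\bar C\otimes_\cO M)=\rk(M)\chi(\bar C)$. Taking $M=k$ shows that $\chi(C\otimes_Rk)=0$. The filtration of $C$ by the increasingly connective modules $C\otimes_R\tau_{\geq q}R$ has graded pieces $(\bar C\otimes_\cO\pi_qR)[q]$. Hence $C$ is moderate, and $\sum_{q<2N}(-1)^q\length(\pi_qC)$ differs by a bounded amount from $\chi(\bar C)\sum_{q<2N}(-1)^q\rk(\pi_qR)$. The latter is bounded in $N$.
\end{proof}

\subsection{Derived fixed loci}
Let $Y\to\cC$ be a morphism of stacks and let $h$ be an automorphism of $Y$ over $\cC$. The \emph{derived fixed locus}
\[Y^h_\cC=Y\times_{Y\times_\cC Y}Y\]
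is the intersection of the graph of $h$ with the diagonal. The \emph{twisted Hochschild homology} is $\HH(Y/\cC;h)=R\Gamma(Y^h_\cC,\cO)$. We drop $\cC$ from the notation when $\cC=\Spec W$, and we write $L\cC=\cC^{\id}$ for the loop stack.

Being limits, fixed loci commute with equivariant fiber products and with base-change in $\cC$. Moreover $Y^h_\cC=Y^h\times_{L\cC}\cC$, where $\cC\to L\cC$ is the inclusion of constant loops. When $\HH(Y;h)$ is moderate, we define the \emph{Lefschetz number}
\[\Lambda(Y,h)=\rho(\HH(Y;h)).\]

\begin{lemma}\label{lem:smooth}
Let $Y\to\cB$ be a smooth equivariant morphism over $\cC$ from a scheme to an algebraic stack. Then $Y^h_\cC\to\cB^h_\cC$ is quasi-smooth of virtual relative dimension zero. If $Y\to\cB$ is \'etale, then so is $Y^h_\cC\to\cB^h_\cC$.
\end{lemma}

\begin{proof}
A point of $Y\times_\cB\cB^h_\cC$ is a point $y$ of $Y$ together with an identification of the images of $y$ and $hy$ in $\cB$. This defines a map to $Y\times_\cB Y$, along which the diagonal pulls back to $Y^h_\cC$. So our morphism is the composite of a base-change of the diagonal $Y\to Y\times_\cB Y$ and a base-change of $Y\to\cB$. The first is a regular immersion whose codimension is the relative dimension of the second.
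\end{proof}

The next result is a twisted form of B\"okstedt periodicity. The use of a polynomial base in its proof follows Krause--Nikolaus \cite{KN22}.

\begin{proposition}\label{prop:bokstedt}
Let $A$ be a regular local $W$-algebra with residue field $k$, and let $\sigma$ be an automorphism with $i(\sigma)<\infty$. Then $\pi_q\HH(A;\sigma)$ has length $i(\sigma)$ for even $q\geq0$ and vanishes for all other $q$. The same holds for $\THH(A;\sigma)$. In particular, $\Lambda(\Spec A,\sigma)=i(\sigma)$.
\end{proposition}

\begin{proof}
For $A=k$, the ring $\pi_*\HH(k)$ is a divided power algebra on a class of degree two, and $\pi_*\THH(k)$ is a polynomial algebra on such a class by B\"okstedt's theorem.

In general, let $z_1,\dots,z_n$ be a regular system of parameters and put $P=W[z_1,\dots,z_n]$. The image of $P$ is $\fm$-adically dense in $A$, so the $n$ elements $\sigma(z_j)-z_j$ generate $I_\sigma$. As $I_\sigma$ is $\fm$-primary, they form a regular sequence. Let $A_\sigma$ denote the twisted bimodule. Then $A_\sigma\otimes_{P\otimes_WP}P$ is the Koszul complex on this sequence, that is, $A/I_\sigma$. Consequently
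\[\HH(A;\sigma)=A\otimes_{A\otimes_WA}A_\sigma\simeq A\otimes_{A\otimes_PA}A/I_\sigma\simeq\HH(A/P)\otimes_AA/I_\sigma.\]
Since $A\otimes_PW\simeq k$, we have $\HH(A/P)\otimes_Ak\simeq\HH(k)$. This has length one in each non-negative even degree and vanishes otherwise, and the claim follows by filtering $A/I_\sigma$ by copies of $k$. For $\THH$, replace $W$ by the sphere spectrum $\mathbb S$ and $P$ by $\mathbb S[z_1,\dots,z_n]$.
\end{proof}

We will repeatedly use that a proper morphism of derived schemes which is almost of finite presentation and of finite Tor-dimension preserves perfect complexes under pushforward, compatibly with base-change \cite[Theorem 6.1.3.2]{SAG}.

\begin{lemma}\label{lem:overk}
Let $h$ be an automorphism of a smooth quasi-projective $k$-scheme $D$ with proper fixed locus. Then $\HH(D;h)$ is moderate and $\Lambda(D,h)=\chi(\HH(D/k;h))$. If $D$ is projective, this integer equals $\sum_q(-1)^q\operatorname{tr}(h^*\mid H^q_{\text{\rm\'et}}(D,\Q_\ell))$.
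\end{lemma}

\begin{proof}
By Lemma \ref{lem:smooth}, the morphism $D^h\to L\Spec k$ is proper and quasi-smooth. So $\HH(D;h)$ is a perfect $\HH(k)$-module whose base-change to $k$ is $\HH(D/k;h)$, and Lemma \ref{lem:perfect}(1) applies with $\rho(\HH(k))=1$. For projective $D$, the number $\chi(\HH(D/k;h))$ is the intersection number of the graph and the diagonal in $D\times_kD$. The last assertion is then the Lefschetz fixed point formula.
\end{proof}

\section{Logarithmic Hochschild homology of semistable schemes}\label{sec:log}

\subsection{Logarithmic fixed loci}
Let $\cA=[\mathbb A^1/\Gm]$ be the stack of line bundles with a section. Let $Y$ be a regular scheme, and let $D_1,\dots,D_r$ be regular divisors with normal crossings, each of which is preserved by an automorphism $h$. They define a morphism $Y\to\cA^r$. A morphism to $\cA$ that classifies a Cartier divisor has no non-trivial automorphisms, so $h$ is an automorphism over $\cA^r$ in a unique way. We call $\HH(Y/\cA^r;h)$ the \emph{twisted logarithmic Hochschild homology}.

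\begin{remark}
The product $Y\times_{\cA^r}Y$ is the log product of Kato--Saito \cite[Section 4]{KS04}. In the presence of a chart, its ring of functions is the linear version of the replete augmented algebra from which Lundemo obtains log $\mathrm{TAQ}$ and log $\THH$ \cite[Proposition 5.8, Remark 6.14]{Lun21}. For $h=\id$ we thus recover log Hochschild homology as in \cite{BLPO23}, and the next lemma is a twisted form of the residue sequences of \cite{RSS15, BLPO23}. We will not need these comparisons.
\end{remark}

For $I\subset\{1,\dots,r\}$ put $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=Y$.

\begin{lemma}\label{lem:residue}
The complex $\HH(Y/\cA^r;h)$ has a finite filtration with graded pieces $\bigoplus_{|I|=j}\HH(D_I;h)[j]$ for $0\leq j\leq r$. If $Y$ is a $k$-scheme, the same holds with $k$ in place of $W$ as the base.
\end{lemma}

\begin{proof}
We have $L\cA=[\{(t,u)\in\mathbb A^1\times\Gm:(u-1)t=0\}/\Gm]$. The closed substack $u=1$ is the stack $\cA$ of constant loops, and the closed substack $t=0$ is $LB\Gm$. There is an exact sequence
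\[0\to\cO_{LB\Gm}\xrightarrow{\ u-1\ }\cO_{L\cA}\to\cO_\cA\to0.\]
Its $r$-fold external power resolves $\cO_{\cA^r}$ by the sheaves $\bigoplus_{|I|=j}\cO_{L\cA_I}$, where $\cA_I\subset\cA^r$ is given by $t_i=0$ for $i\in I$. Since $D_I=Y\times_{\cA^r}\cA_I$, we have $D_I^h=Y^h\times_{L\cA^r}L\cA_I$. Pull the resolution back to $Y^h$ and take global sections.
\end{proof}

\subsection{Traits and Swan characters}
By a \emph{trait} we mean $T=\Spec\cO$, where $\cO$ is a discrete valuation ring that is finite over $W$ or over the henselization of $k[t]$ at the origin. Let $\varpi$ be a uniformizer and $s$ the closed point. For a finite group $\Gamma$ of automorphisms of $T$, the Swan character is given by $\sw(g)=1-i(g)$ for $g\neq1$, together with the condition $\sum_g\sw(g)=0$. By the theorems of Artin and Serre, it is the character of a $\Q_\ell$-representation of $\Gamma$; see \cite{Ser60} and \cite[Section 19.2]{Ser77}. If a finite group $H$ acts on $T$, we also write $\sw$ for the inflation to $H$ of the Swan character of its image.

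\begin{lemma}\label{lem:trait}
Let $g\in\Gamma$ and put $R=\HH(T/\cA;g)$, where $T\to\cA$ classifies $s$. Then $T^g_\cA=\Spec R$ and $\pi_0R=\cO/(g\varpi/\varpi-1)$.
\begin{enumerate}
\item If $g\neq1$, then $R$ is moderate and $\rho(R)=-\sw(g)$.
\item If $g=1$, then $R$ satisfies the hypotheses of Lemma \ref{lem:perfect}(2).
\end{enumerate}
\end{lemma}

\begin{proof}
The map $T^g\to L\cA$ is given by $(t,u)=(\varpi,g\varpi/\varpi)$, and $T^g_\cA$ is the locus $u=1$. This gives the first assertion. By Lemma \ref{lem:residue} there is a cofiber sequence $\HH(k)\to\HH(\cO;g)\to R$, so (1) follows from Proposition \ref{prop:bokstedt}.

For (2) it suffices to consider $\HH(\cO)$. If $\cO$ is finite flat over $W$, then $\cO=W[z]/(E)$ for an Eisenstein polynomial $E$, and $\pi_q\HH(\cO)$ is cyclic and torsion for $q>0$. Otherwise $\cO$ is ind-\'etale over $k[z]=k\otimes_WW[z]$. Then $\HH(\cO)\simeq\cO\otimes_{k[z]}(\HH(k)\otimes_W\HH(W[z]))$, whose homology is free of rank one in every non-negative degree.
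\end{proof}

\subsection{Semistable schemes}
A quasi-projective $T$-scheme $Y$ is \emph{strictly semistable} if its generic fiber is smooth and every point of its special fiber has a Zariski neighborhood which is smooth over some $\cO[t_1,\dots,t_m]/(t_1\cdots t_m-\varpi)$. Let $D_i$ denote the irreducible components of the special fiber, and put $D^{(j)}=\coprod_{|I|=j}D_I$. Suppose that a finite group $H$ acts compatibly on $Y$ and $T$. The action is \emph{strict} if $hD_i\cap D_i\neq\emptyset$ implies $hD_i=D_i$.

\begin{proposition}\label{prop:semistable}
Suppose that the action is strict, and let $h\in H$ be an element whose fixed locus is set-theoretically a proper subscheme of the special fiber. Then $\HH(Y;h)$ is moderate and
\begin{equation}\label{eq:semistable}
\Lambda(Y,h)=\sum_{j\geq1}(-1)^{j-1}\bigl(1-j\cdot\sw(h)\bigr)\,\Lambda(D^{(j)},h).
\end{equation}
\end{proposition}

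\begin{proof}
By strictness, a component that is not preserved by $h$ contains no fixed point. Removing all such components changes none of the fixed loci in question, so we may assume that $h$ preserves each of $D_1,\dots,D_r$. Put
\[C=\HH(Y/\cA^r;h)\qquad\text{and}\qquad\lambda=\sum_{j\geq1}(-1)^{j-1}j\,\Lambda(D^{(j)},h).\]
By Lemmas \ref{lem:overk} and \ref{lem:residue}, it suffices to prove that $C$ is moderate and that
\begin{equation}\label{eq:logformula}
\rho(C)=-\sw(h)\,\lambda.
\end{equation}

Let $g$ be the automorphism of $T$ induced by $h$, and let $R=\HH(T/\cA;g)$. The product map $\cA^r\to\cA$ is flat. Since $\sum D_i$ is the pullback of $s$, there is an equivariant morphism
\[Y\to\cB:=T\times_\cA\cA^r\]
over $\cA^r$. It is smooth by semistability. We have $\cB^h_{\cA^r}=\Spec R\times_\cA\cA^r$, which is flat over $R$. By Lemma \ref{lem:smooth}, the morphism $Y^h_{\cA^r}\to\Spec R$ therefore has finite Tor-dimension. It is proper by hypothesis, so $C$ is a perfect $R$-module.

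If $R=0$, then $C=0$, $g\neq1$ and $\sw(g)=0$, so \eqref{eq:logformula} holds. Otherwise $\pi_0R$ is local with residue field $k$, and we claim that
\begin{equation}\label{eq:rank}
\chi(C\otimes_Rk)=\lambda.
\end{equation}
Granting this, \eqref{eq:logformula} follows for $g\neq1$ from Lemmas \ref{lem:perfect}(1) and \ref{lem:trait}(1). For $g=1$, the module $C\otimes_R\cO$ is torsion because the fixed locus lies over $s$. Lemmas \ref{lem:perfect}(2) and \ref{lem:trait}(2) then show that $C$ is moderate and that $\rho(C)$ and $\lambda$ both vanish.

It remains to prove \eqref{eq:rank}. The point $s\to\Spec R=T^g_\cA$ makes $s\to T$ an equivariant morphism over $\cA$, for the trivial action on $s$. Hence $\cB_s=s\times_\cA\cA^r\to\cB$ is equivariant for the trivial action on $\cB_s$. The special fiber $Y_s=Y\times_\cB\cB_s$ thus carries an automorphism over $\cB_s$, and
\[C\otimes_Rk\simeq R\Gamma(F,\cO),\qquad F=Y^h_{\cA^r}\times_{\cB^h_{\cA^r}}\cB_s=(Y_s)^h_{\cB_s}.\]

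The stack $\cB_s$ classifies $r$ line bundles with sections $(\mathcal L_i,t_i)$ over a $k$-scheme, together with a trivialization of $\bigotimes\mathcal L_i$, subject to $t_1\cdots t_r=0$. Let $\cC_i\subset\cB_s$ be the locus $t_i=0$. Forgetting the $i$th line bundle identifies $\cC_i$ with $\cA_k^{r-1}$, and $Y_s\times_{\cB_s}\cC_i=D_i$. It follows that
\[F_i:=F\times_{\cB_s}\cC_i\simeq(D_i)^h_{\cA_k^{r-1}}\]
is the logarithmic fixed locus of $h$ on $D_i$ over $k$, formed with respect to the divisors $D_i\cap D_{i'}$ for $i'\neq i$.

The ideals $(t_1\cdots t_{i-1})$ filter $\cO_{\cB_s}$ with graded pieces that are line bundles on the $\cC_i$. Hence $\chi(F,\cO)=\sum_i\chi(F_i,\mathcal M_i)$ for certain line bundles $\mathcal M_i$. Now $\cA_k^{r-1}$ is smooth of dimension zero, so $F_i$ is a projective quasi-smooth $k$-scheme of virtual dimension zero by Lemma \ref{lem:smooth}. By virtual Riemann--Roch \cite{FG10}, the number $\chi(F_i,\mathcal M)$ is the degree of the virtual fundamental class for every line bundle $\mathcal M$. We may therefore replace $\mathcal M_i$ by $\cO$. Lemmas \ref{lem:residue} and \ref{lem:overk} now give
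\[\chi(F,\cO)=\sum_i\sum_{I\ni i}(-1)^{|I|-1}\Lambda(D_I,h)=\lambda.\qedhere\]
\end{proof}

\section{Lefschetz numbers of singular schemes}\label{sec:singular}

\subsection{The setting}\label{ss:setting}
Let $V$ be either $W$ or $k$, and let $B$ be the henselization of $V[y_1,\dots,y_m]$ at the closed point $(p,y_1,\dots,y_m)$. Let $A$ be a regular local ring that is finite and free over $B$. Suppose that a finite group $G$ acts on $A$ by $B$-algebra automorphisms, with $i(\sigma)<\infty$ for all $\sigma\neq1$. Put $X=\Spec A$ and let $x$ be its closed point.

Let $\cP$ be the category of ordinary projective $X$-schemes. An \emph{action} of a finite group $H$ on $Z\in\cP$ consists of a homomorphism $H\to G$ and an action on the scheme $Z$ for which $Z\to X$ is equivariant. We write $H^\circ$ for the set of elements of $H$ with non-trivial image in $G$.

\begin{definition}
A \emph{Galois cover} of $Z\in\cP$ away from a closed subscheme $Z'$ is a morphism $f\colon Y\to Z$ in $\cP$ together with an action of a finite group $N$ on $Y$ over $Z$, such that over $Z\setminus Z'$ the morphism $f$ is finite and each geometric fiber is a single $N$-orbit. We write $Y'$ for the ordinary preimage of $Z'$.

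If $H$ acts on $Z$ and preserves $Z'$, the cover is \emph{equivariant} if we are given an extension $1\to N\to H'\to H\to1$ and an extension of the $N$-action on $Y$ to $H'$ for which $f$ is equivariant.
\end{definition}

The aim of this section is the following.

\begin{proposition}\label{prop:lefschetz}
To each $Z\in\cP$ and each automorphism $h$ of $Z$ over an element $\sigma\neq1$ of $G$ one can attach a real number $\Lambda(Z,h)$ such that the following hold.
\begin{enumerate}
\item If $Z$ is regular, then $\HH(Z;h)$ is moderate and $\Lambda(Z,h)=\rho(\HH(Z;h))$.
\item The number $\Lambda(Z,h)$ is invariant under conjugation by isomorphisms lying over elements of $G$. If $h$ permutes the summands of $Z=\coprod Z_a$, then $\Lambda(Z,h)=\sum_{hZ_a=Z_a}\Lambda(Z_a,h)$.
\item For an equivariant Galois cover $Y\to Z$ away from $Z'$ and for $h\in H^\circ$,
\[\Lambda(Z,h)-\Lambda(Z',h)=\frac1{|N|}\sum_{h'\mapsto h}\bigl(\Lambda(Y,h')-\Lambda(Y',h')\bigr).\]
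\end{enumerate}
\end{proposition}

The proof is given at the end of the section. We first produce enough Galois covers, and then construct the trace.

\subsection{Galois alterations}
We use de Jong's theorems on equivariant alterations \cite[Theorem 7.3]{dJ96}, \cite[Theorem 5.9]{dJ97}. Over a trait we need the refinement due to Gabber, for which see \cite[Proposition 4.4.1]{Vid04} and \cite[Section 4]{Zhe09}. Strict semistability and strictness of the action are obtained from de Jong's pluri-nodal fibrations by an equivariant subdivision as in \cite{KKMS73}.

\begin{theorem}[de Jong, Gabber]\label{thm:dejong}
Let $Z$ be an integral scheme which is either projective over $k$, or flat and quasi-projective over a trait $T_0$. Let a finite group $H$ act on $Z$ over this base. Then there exist an extension of finite groups $1\to N\to H'\to H\to1$, an integral $H'$-scheme $Y$, and an equivariant projective alteration $Y\to Z$ such that the function field of $Y/N$ is purely inseparable over that of $Z$, and such that:
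\begin{enumerate}
\item in the first case, $Y$ is smooth over $k$;
\item in the second case, $Y$ is strictly semistable over a trait $T$ finite over $T_0$, and $H'$ acts on $T$ over $T_0$ so that $Y\to T$ is equivariant and the action on $Y$ is strict.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:covers}
Let $Z\in\cP$ be integral with an action of $H$. There is an equivariant Galois cover $Y\to Z$ away from some $Z'$ such that $Y$ is regular, $Z'$ and $Y'$ have smaller dimension than $Z$, and one of the following holds.
\begin{enumerate}
\item[(a)] The scheme $Y$ is smooth and projective over $k$.
\item[(b)] There are finitely many regular $D^{(j)}\in\cP$ with $H'$-action, of smaller dimension than $Z$, and an action of $H'$ on a trait, such that \eqref{eq:semistable} holds for all $h\in H'^\circ$.
\end{enumerate}
\end{proposition}

\begin{proof}
An alteration as in Theorem \ref{thm:dejong} is a Galois cover away from a nowhere dense $H$-stable closed subscheme. If $Z$ lies over $x$, we therefore obtain (a).

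Otherwise one of $p,y_1,\dots,y_m$ is non-zero on $Z$. If $p$ is non-zero on $Z$, put $X_0=X$ and $T_0=\Spec W$. If not, choose $y_i$ non-zero on $Z$, put $X_0=\Spec(A/pA)$, and let $T_0$ be the henselization of $\Spec k[y_i]$ at the origin. In both cases $Z$ is an $X_0$-scheme, $G$ acts on $X_0$ over $T_0$, and $Z$ is flat over $T_0$.

Since $A$ is finite over $B$, the $G$-scheme $X_0$ is the henselization at $x$ of an affine $G$-scheme $X_1$ of finite type over $T_0$. Replacing $X_1$ by an equivariant \'etale neighborhood of $x$, we may assume that $x$ is the only fixed point of any $\sigma\neq1$, and that $Z=Z_1\times_{X_1}X_0$ for a projective $X_1$-scheme $Z_1$ with $H$-action. Replacing $Z_1$ by the schematic image of $Z$, we may assume that $Z_1$ is integral and flat over $T_0$.

Apply Theorem \ref{thm:dejong}(2) to obtain $Y_1\to Z_1$, with strata $D_1^{(j)}$. Let $Y$ and $D^{(j)}$ be their base-changes along the pro-\'etale morphism $X_0\to X_1$. These are regular objects of $\cP$, and $Y\to Z$ is an equivariant Galois cover away from a nowhere dense $Z'$. The components of $Y$ are generically finite over $Z$, and $Y'$ and the images of the $D^{(j)}$ are nowhere dense in $Y$. This gives the bounds on the dimensions.

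Let $h\in H'^\circ$ have image $\sigma$ in $G$. Its fixed locus on $Y_1$ lies over $x$, so it is a proper subscheme of the special fiber, and Proposition \ref{prop:semistable} applies to $Y_1$. By Lemma \ref{lem:smooth}, the map $X_0^\sigma\to X_1^\sigma$ is pro-\'etale. It is an isomorphism on ordinary fixed schemes, hence an equivalence. So $Y^h\simeq Y_1^h$, and likewise for the strata. This proves (b).
\end{proof}

\subsection{$K$-theoretic correspondences}
Write $\Coh$ for the stable $\infty$-category of bounded complexes with coherent homology. For $S,Z\in\cP$ with $S$ regular, put
\[\cG_Z(S)=K\bigl(\Fun_A(\Coh(S),\Coh(Z))\bigr)\otimes\Q,\]
the rationalized connective $K$-theory of the $\infty$-category of exact $A$-linear functors. Since $K$-theory is lax symmetric monoidal \cite{BGT14}, composition of functors defines a category $\cK$ enriched in connective spectra. Its objects are the regular $S\in\cP$, and its mapping spectra are $\cK(S,Y)=\cG_Y(S)$. Each $\cG_Z$ is a right $\cK$-module, covariantly functorial in $Z$ by pushforward, and $\cG_Z$ is representable when $Z$ is regular.

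\begin{lemma}\label{lem:kernels}
Integral transforms give an equivalence
\[\Coh(S\times_XZ)\simeq\Fun_A(\Coh(S),\Coh(Z)).\]
In particular, $\cG_Z(S)$ is the rational $G$-theory of the ordinary fiber product of $S$ and $Z$ over $X$.
\end{lemma}

\begin{proof}
This is an instance of a phenomenon studied in \cite{BNP17}. As $S$ is regular, $\Coh(S)$ consists of the perfect complexes. So exact $A$-linear functors from $\Coh(S)$ to quasi-coherent complexes on $Z$ correspond to quasi-coherent kernels $\cF$ on $S\times_XZ$ \cite[Theorem 1.2]{BFN10}. If $\cF$ is bounded and coherent, then the functor takes values in $\Coh(Z)$ by properness. Conversely, embed $S$ in $\mathbb P^d_X$. By Beilinson's resolution of the diagonal, the pushforward of $\cF$ to $\mathbb P^d_Z$ is a finite extension of external products of vector bundles on $\mathbb P^d$ with values of the functor. It is therefore bounded and coherent if these values are. The last assertion is the theorem of the heart \cite{Bar15}.
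\end{proof}

\begin{lemma}\label{lem:descent}
For a Galois cover $Y\to Z$ away from $Z'$, pushforward induces an equivalence
\[\cofib(\cG_{Y'}\to\cG_Y)_{hN}\xrightarrow{\ \simeq\ }\cofib(\cG_{Z'}\to\cG_Z).\]
\end{lemma}

\begin{proof}
We follow \cite{GS09}. Evaluate at $S$ and apply Lemma \ref{lem:kernels} and Quillen's localization theorem \cite{Qui73}. It remains to show that $f_*\colon(G_*(U')\otimes\Q)_N\to G_*(U)\otimes\Q$ is bijective, for a finite morphism $f\colon U'\to U$ of noetherian schemes whose geometric fibers are single $N$-orbits. By localization, continuity, d\'evissage and noetherian induction, we may assume that $U$ is the spectrum of a field and that $U'$ is reduced. Then $f_*f^*$ is multiplication by the degree. The components of $U'\times_UU'$ are the graphs of the elements of $N$, all with the same multiplicity, so $f^*f_*$ is a positive rational multiple of $\sum_{n\in N}n_*$. The claim follows.
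\end{proof}

\begin{corollary}\label{cor:perfect}
For every $Z\in\cP$, the $\cK$-module $\cG_Z$ is perfect.
\end{corollary}

\begin{proof}
We argue by induction on $\dim Z$. The disjoint union of the reduced irreducible components of $Z$ is a Galois cover, with $N=1$, away from the union of their pairwise intersections. So Lemma \ref{lem:descent} reduces us to integral $Z$. Choose a cover as in Proposition \ref{prop:covers}. Then $\cG_Y$ is representable, and $\cG_{Y'}$ and $\cG_{Z'}$ are perfect by induction. Rational homotopy orbits are retracts, so $\cG_Z$ is perfect by Lemma \ref{lem:descent}.
\end{proof}

\subsection{The twisted trace}
Fix $\sigma\neq1$ in $G$. For $Z\in\cP$, let $\sigma Z$ be the same scheme with its structure morphism composed with $\sigma$. An automorphism of $Z$ over $\sigma$ is then an isomorphism $\sigma Z\to Z$ in $\cP$. By transport of structure, $\sigma$ acts on $\cK$ and on its modules, and it carries $\cG_Z$ to $\cG_{\sigma Z}$.

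Let $S\in\cP$ be regular and let $\cF\in\Coh(\sigma S\times_XS)$. The $A$-linear functor $\Coh(\sigma S)\to\Coh(S)$ with kernel $\cF$ is in particular a $W$-linear endofunctor of $\Coh(S)$. Its Hochschild homology is
\[\HH(S;\cF)=R\Gamma(S,\Delta^*\iota_*\cF),\]
where $\iota\colon\sigma S\times_XS\to S\times_WS$ is the canonical map and $\Delta$ is the diagonal. If $\cF$ is the graph of an automorphism $h$, this is $\HH(S;h)$.

\begin{lemma}\label{lem:moderate}
The complex $\HH(S;\cF)$ is moderate.
\end{lemma}

\begin{proof}
The pullback of $\iota$ along $\Delta$ is $S\times_XX^\sigma$. By Proposition \ref{prop:bokstedt}, this is a noetherian derived scheme whose truncation is projective over the artinian ring $A/I_\sigma$. By base-change, $\HH(S;\cF)$ is the complex of global sections of an almost perfect complex on it. So $\HH(S;\cF)$ is bounded below, and its homology groups have finite length and are annihilated by $I_\sigma\supset\fm^c$, where $c=i(\sigma)$.

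For $z\in\fm$, the group $\pi_q\HH(S;\cF)/z$ embeds in $\pi_q\HH(S;\cF/z)$, where $\cF/z$ is the cofiber of $z$. Hence
\[\length\pi_q\HH(S;\cF)\leq c\cdot\length\pi_q\HH(S;\cF/z).\]
Applying this to a regular system of parameters, we may replace $\cF$ by $\cF\otimes_Ak$. By d\'evissage, we may then assume that $\cF$ is a coherent sheaf on $S_x\times_kS_x$, where $S_x$ is the ordinary fiber of $S$ over $x$.

Every such sheaf lies in the thick subcategory generated by the external products $\cE\boxtimes_k\cE'$ of coherent sheaves on $S_x$. This follows by noetherian induction on the two factors from the case of smooth affine varieties, since $k$ is perfect; see \cite[Section 6]{Lunts10}. Finally,
\[\HH(S;\cE\boxtimes_k\cE')\simeq R\Gamma(S,\cE\otimes_{\cO_S}\cE')\otimes_{k\otimes_Wk}k.\]
The first factor is bounded with homology of finite length, since $S$ is regular and $S_x$ is proper. As a module over $k\otimes_Wk$, it is thus built from finitely many shifts of $k$. So the right-hand side is built from finitely many shifts of $\HH(k)$, which is moderate.
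\end{proof}

\begin{construction}\label{con:trace}
The growth rate of $\HH(S;\cF)$ is additive in $\cF$. It therefore defines a $\Q$-linear map $\Lambda\colon\pi_0\cK(\sigma S,S)\to\mathbb R$. Hochschild homology of a composite of two $W$-linear functors does not depend on the order of composition, so
\begin{equation}\label{eq:cyclic}
\Lambda(b\circ a)=\Lambda(a\circ\sigma b)\qquad\text{for }a\colon\sigma S\to\tilde S\text{ and }b\colon\tilde S\to S.
\end{equation}

Disjoint unions are direct sums in $\pi_0\cK$, so every finitely generated projective $\pi_0\cK$-module $P$ is a retract of a representable one. By \eqref{eq:cyclic}, the map $\Lambda$ extends uniquely to morphisms $\sigma P\to P$ in such a way that \eqref{eq:cyclic} continues to hold. For a bounded complex $P_\bullet$ of such modules and a chain map $\phi\colon\sigma P_\bullet\to P_\bullet$, put
\[\Lambda(\phi)=\sum_q(-1)^q\Lambda(\phi_q).\]
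This satisfies \eqref{eq:cyclic}. It vanishes on null-homotopic maps, again by \eqref{eq:cyclic}. It is additive for mapping cones, on which the induced map is triangular.

Since $\cK$ is connective, there is a $\sigma$-equivariant map $\cK\to\pi_0\cK$. Extension of scalars along it is an exact functor from perfect $\cK$-modules to complexes as above. We obtain a number $\Lambda(\phi)$ for every perfect $\cK$-module $M$ and every $\phi\colon\sigma M\to M$. It depends linearly on the homotopy class of $\phi$, satisfies \eqref{eq:cyclic}, and is additive for morphisms of cofiber sequences.
\end{construction}

\begin{proof}[Proof of Proposition \ref{prop:lefschetz}]
Define $\Lambda(Z,h)$ as the trace of $h_*\colon\sigma\cG_Z\to\cG_Z$, which makes sense by Corollary \ref{cor:perfect}. Property (1) follows from Lemma \ref{lem:moderate} and the definition. The first part of (2) holds by transport of structure, and the second because the trace of a matrix is the sum of the traces of its diagonal entries.

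For (3), put $M=\cofib(\cG_{Y'}\to\cG_Y)$ and $\bar M=\cofib(\cG_{Z'}\to\cG_Z)$. By Lemma \ref{lem:descent}, the pushforward $f_*\colon M\to\bar M$ has a section $v$ in the homotopy category with $vf_*=e:=|N|^{-1}\sum_{n\in N}n_*$. Choose $h'$ above $h$. Then $h_*=f_*\circ h'_*\circ\sigma v$ on $\bar M$, so \eqref{eq:cyclic} gives
\[\Lambda(h_*\mid\bar M)=\Lambda(h'_*\circ\sigma e\mid M)=\frac1{|N|}\sum_{n\in N}\Lambda((h'n)_*\mid M).\]
Additivity turns this into the asserted formula.
\end{proof}

\section{The proof of Serre's conjecture}\label{sec:proof}

We first prove a statement about all projective $X$-schemes in the setting of Section \ref{ss:setting}, and then reduce Theorem \ref{thm:main} to that setting.

\subsection{Lefschetz numbers are characters}
Given $H\to G$, call a function on $H^\circ$ \emph{good} if it is rational-valued and is the restriction of a virtual $\Q_\ell$-character of $H$. Good functions form a ring. They are preserved by induction from subgroups, because the complement of $H^\circ$ is a normal subgroup. If $H'\to H$ is surjective with kernel $N$, they are also preserved by averaging over the fibers, which corresponds to taking $N$-invariants.

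\begin{theorem}\label{thm:general}
For every $Z\in\cP$ with an action of a finite group $H$, the function $h\mapsto\Lambda(Z,h)$ on $H^\circ$ is good.
\end{theorem}

\begin{proof}
We argue by induction on $\dim Z$, for all $H$ at once. The empty scheme has Lefschetz number zero. By Proposition \ref{prop:lefschetz}(3) and the inductive hypothesis, we may replace $Z$ by the disjoint union of its reduced irreducible components. By Proposition \ref{prop:lefschetz}(2), the function is then a sum of functions induced from the stabilizers of components. So we may assume that $Z$ is integral.

Choose a Galois cover $Y\to Z$ as in Proposition \ref{prop:covers}. The functions $\Lambda(Z',-)$ and $\Lambda(Y',-)$ are good by induction. By Proposition \ref{prop:lefschetz}(3), it suffices to show that $\Lambda(Y,-)$ is good on $H'^\circ$. In case (a) this is Lemma \ref{lem:overk}. In case (b) we have
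\[\Lambda(Y,-)=\sum_{j\geq1}(-1)^{j-1}(1-j\cdot\sw)\,\Lambda(D^{(j)},-).\]
Here $\sw$ is an integer-valued $\Q_\ell$-character of $H'$, and each $\Lambda(D^{(j)},-)$ is good by induction.
\end{proof}

\subsection{Algebraization}
From now on, tensor products are the ordinary ones.

\begin{lemma}\label{lem:algebraize}
Let $A$ and $G$ be as in Section \ref{ss:setup}, and suppose that $A/\fm$ has characteristic $p>0$. Let $k$ be an algebraic closure of $A/\fm$. Then there is an action of $G$ as in Section \ref{ss:setting} with the same numbers $i(\sigma)$.
\end{lemma}

\begin{proof}
By hypotheses (1) and (3), the completion of $A^G$ is a complete noetherian local ring with residue field $A/\fm$. Choosing a map to it from a Cohen ring $W_0$ of this field, we see that $G$ acts on $\hat A$ by $W_0$-algebra automorphisms. Choose a local homomorphism $W_0\to W$ lifting $A/\fm\subset k$, and put $A'=\hat A\,\hat\otimes_{W_0}W$. This is a complete noetherian local ring, flat over $A$, with maximal ideal $\fm A'$ and residue field $k$. It is therefore regular, and the action of $G$ on it has the same numbers $i(\sigma)$.

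Let $V=k$ if $p=0$ in $A'$, and let $V=W$ otherwise. Since $A'$ is integral over its ring of invariants, we may choose invariant elements $y_1,\dots,y_m$ that form a system of parameters of $A'/p$. Then $A'$ is finite over $\hat B=V[[y_1,\dots,y_m]]$. It is free over $\hat B$, as both rings are regular of the same dimension.

Let $B$ be as in Section \ref{ss:setting} and let $\fn$ be its maximal ideal. Choose $c\geq2$ such that $\fn^{c-1}A'\subset I_\sigma$ for all $\sigma\neq1$. In a basis of $A'$, the multiplication, the unit and the $G$-action are given by a solution in $\hat B$ of a finite system of polynomial equations with integer coefficients. By Artin approximation \cite[Theorem 1.10]{Art69}, there is a solution in $B$ congruent to it modulo $\fn^c$. We obtain a finite free commutative $B$-algebra $A''$ with $G$-action and an equivariant isomorphism $A''/\fn^cA''\cong A'/\fn^cA'$.

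The ring $A''$ is local and has the same dimension and embedding dimension as $A'$, so it is regular. Let $I''_\sigma\subset A''$ be the ideal of fixed points of $\sigma\neq1$. Then $\fn^{c-1}A''\subset I''_\sigma+\fn^cA''$, so $\fn^{c-1}A''\subset I''_\sigma$ by Nakayama's lemma. Hence $A''/I''_\sigma\cong A'/I_\sigma$.
\end{proof}

We record one elementary fact. If $\sigma\neq1$ has order invertible in $A$, then its fixed scheme is regular. Being artinian, it is the reduced point, so $i(\sigma)=1$. Since $I_{\sigma^a}\subset I_\sigma$, we also have $i(\sigma)=1$ whenever some power $\sigma^a\neq1$ has order invertible in $A$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $A/\fm$ has characteristic zero, then $a_G=\reg_G-1$ by the preceding fact, and the theorem is clear. Otherwise, Lemma \ref{lem:algebraize} lets us assume that we are in the setting of Section \ref{ss:setting}. Apply Theorem \ref{thm:general} with $Z=X$ and $H=G$. By Proposition \ref{prop:bokstedt}, we obtain a virtual $\Q_\ell$-character $\theta$ with $\theta(\sigma)=i(\sigma)$ for all $\sigma\neq1$. Then
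\[a_G=\langle\theta,1\rangle\,\reg_G-\theta,\]
since the two sides agree away from the identity and are both orthogonal to the trivial character. Thus $a_G$ is a virtual $\Q_\ell$-character.

For a complex character $\psi$ of $G$ we have
\[\langle a_G,\psi\rangle=\frac1{|G|}\sum_{\sigma\neq1}i(\sigma)\bigl(\psi(1)-\psi(\sigma^{-1})\bigr),\]
and each summand has non-negative real part. So every absolutely irreducible character occurs in $a_G$ with non-negative multiplicity. The characters of distinct simple $\Q_\ell[G]$-modules are orthogonal, so these too occur with non-negative multiplicity. Hence $a_G$ is the character of a $\Q_\ell$-representation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:swan}]
We argue as Serre does in dimension one. For $\sigma\neq1$ we have $\sw_G(\sigma)=1-i(\sigma)$, which vanishes if the order of $\sigma$ is divisible by $\ell$. By Theorem \ref{thm:main} and \cite[Section 16.2, Theorem 37]{Ser77}, the function $\sw_G$ is therefore an integral combination of characters of indecomposable projective $\Z_\ell[G]$-modules. Consider a simple $\mathbb F_\ell[G]$-module with Brauer character $\phi$. Since $\sum_\sigma\sw_G(\sigma)=0$, the coefficient of its projective cover is a positive multiple of
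\[\sum_\sigma\bigl(i(\sigma)-1\bigr)\bigl(\phi(1)-\phi(\sigma^{-1})\bigr),\]
where $\sigma$ runs over the non-trivial elements of order prime to $\ell$. Each summand has non-negative real part, so all the coefficients are non-negative.
\end{proof}

\begin{thebibliography}{KKMS73}

\bibitem[Abb00]{Abb00} A. Abbes, \emph{The Grothendieck--Ogg--Shafarevich formula for arithmetic surfaces}, J. Algebraic Geom. \textbf{9} (2000).

\bibitem[Abe24]{Abe24} T. Abe, \emph{On the Serre conjecture for Artin characters in the geometric case}, preprint, 2024.

\bibitem[Art69]{Art69} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[Bar15]{Bar15} C. Barwick, \emph{On exact $\infty$-categories and the theorem of the heart}, Compos. Math. \textbf{151} (2015).

\bibitem[BFN10]{BFN10} D. Ben-Zvi, J. Francis and D. Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. \textbf{23} (2010).

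\bibitem[BNP17]{BNP17} D. Ben-Zvi, D. Nadler and A. Preygel, \emph{Integral transforms for coherent sheaves}, J. Eur. Math. Soc. \textbf{19} (2017).

\bibitem[BP24]{BP24} D. Beraldo and M. Pippi, \emph{Proof of the Deligne--Milnor conjecture}, preprint, 2024.

\bibitem[BLP{\O}23]{BLPO23} F. Binda, T. Lundemo, D. Park and P. A. {\O}stv{\ae}r, \emph{A Hochschild--Kostant--Rosenberg theorem and residue sequences for logarithmic Hochschild homology}, Adv. Math. \textbf{435} (2023).

\bibitem[BGT14]{BGT14} A. J. Blumberg, D. Gepner and G. Tabuada, \emph{Uniqueness of the multiplicative cyclotomic trace}, Adv. Math. \textbf{260} (2014).

\bibitem[dJ96]{dJ96} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[dJ97]{dJ97} A. J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier \textbf{47} (1997).

\bibitem[FG10]{FG10} B. Fantechi and L. G\"ottsche, \emph{Riemann--Roch theorems and elliptic genus for virtually smooth schemes}, Geom. Topol. \textbf{14} (2010).

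\bibitem[GS09]{GS09} H. Gillet and C. Soul\'e, \emph{Motivic weight complexes for arithmetic varieties}, J. Algebra \textbf{322} (2009).

\bibitem[KSS88]{KSS88} K. Kato, S. Saito and T. Saito, \emph{Artin characters for algebraic surfaces}, Amer. J. Math. \textbf{110} (1988).

\bibitem[KS04]{KS04} K. Kato and T. Saito, \emph{On the conductor formula of Bloch}, Publ. Math. IH\'ES \textbf{100} (2004).

\bibitem[KS13]{KS13} K. Kato and T. Saito, \emph{Ramification theory for varieties over a local field}, Publ. Math. IH\'ES \textbf{117} (2013).

\bibitem[KKMS73]{KKMS73} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. \textbf{339}, Springer, 1973.

\bibitem[KN22]{KN22} A. Krause and T. Nikolaus, \emph{B\"okstedt periodicity and quotients of DVRs}, Compos. Math. \textbf{158} (2022).

\bibitem[Lun21]{Lun21} T. Lundemo, \emph{On the relationship between logarithmic TAQ and logarithmic THH}, Doc. Math. \textbf{26} (2021).

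\bibitem[Lunts10]{Lunts10} V. A. Lunts, \emph{Categorical resolution of singularities}, J. Algebra \textbf{323} (2010).

\bibitem[Lur18]{SAG} J. Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem[Mat17]{Mat17} A. Mathew, \emph{THH and base-change for Galois extensions of ring spectra}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem[Qui73]{Qui73} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. \textbf{341}, Springer, 1973.

\bibitem[Rog09]{Rog09} J. Rognes, \emph{Topological logarithmic structures}, Geom. Topol. Monogr. \textbf{16} (2009).

\bibitem[RSS15]{RSS15} J. Rognes, S. Sagave and C. Schlichtkrull, \emph{Localization sequences for logarithmic topological Hochschild homology}, Math. Ann. \textbf{363} (2015).

\bibitem[Ser60]{Ser60} J.-P. Serre, \emph{Sur la rationalit\'e des repr\'esentations d'Artin}, Ann. of Math. \textbf{72} (1960).

\bibitem[Ser77]{Ser77} J.-P. Serre, \emph{Linear representations of finite groups}, Graduate Texts in Math. \textbf{42}, Springer, 1977.

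\bibitem[TV22]{TV22} B. To\"en and G. Vezzosi, \emph{Trace and K\"unneth formulas for singularity categories and applications}, Compos. Math. \textbf{158} (2022).

\bibitem[Vid04]{Vid04} I. Vidal, \emph{Th\'eorie de Brauer et conducteur de Swan}, J. Algebraic Geom. \textbf{13} (2004).

\bibitem[WG91]{WG91} C. A. Weibel and S. C. Geller, \emph{\'Etale descent for Hochschild and cyclic homology}, Comment. Math. Helv. \textbf{66} (1991).

\bibitem[Zhe09]{Zhe09} W. Zheng, \emph{Sur l'ind\'ependance de $l$ en cohomologie $l$-adique sur les corps locaux}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\end{thebibliography}

\end{document}
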